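# Hypoellipticity for randomly forced two-dimensional fluids, down to zero viscosity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Euler and Navier–Stokes equations on the two-torus, forced by finitely many Brownian motions (four suffice). At positive viscosity, Mattingly and Pardoux showed that finitely many Fourier modes have a smooth density. We prove this at zero viscosity, with bounds that are uniform in the viscosity. The result holds jointly with the positions and velocities of finitely many distinct fluid particles. Moreover, the multi-point velocity distributions are smooth functions of the points of observation, as long as these are distinct. All weak solutions whose initial vorticity lies in every $L^p$, $p<\infty$, are covered.

**MSC2020:** 60H15 (primary); 35Q31, 60H07, 35H10, 76F55

**Keywords:** stochastic Euler equation, Hörmander condition, Lagrangian coordinates, smooth densities, inviscid limit

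## Introduction and main results

The statistical theory of turbulence describes a fluid through probability densities: those of its Fourier modes, of its particles, and of its velocity at several points [Lun67]. The random force is supposed to act on a few large scales only, and the viscosity is supposed to be negligible. In this paper we prove that, in two dimensions, these densities exist and are smooth in that regime.

For the Navier–Stokes equations at a fixed positive viscosity there is a well-developed theory. Mattingly and Pardoux [MP06] proved that four forced modes give every finite-dimensional projection a smooth positive density. Hairer and Mattingly [HM06, HM11] built on this to prove unique ergodicity and a Hörmander theorem for semilinear parabolic equations. Existence of densities also follows from analyticity and controllability [AKSS07], and hypoellipticity for systems including fluid particles is used in [BBP22, CR26]. The bracket condition of [MP06] does not involve the viscosity, but the estimates in this theory do, since they rest on parabolic smoothing. Bounds uniform in the viscosity are known for finite-dimensional truncations, with a suitably scaled noise [BL21].

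For the stochastic Euler equations one has global solutions [BF99, BP01, GV14]. With a linear drag there are invariant measures [BF20], and there is a mixing theorem for bounded noise [BFZ26]. We know of no previous result on the smoothness of densities. Two obstacles stand in the way of Malliavin calculus. For smooth data, the classical bounds on Sobolev norms are doubly exponential, and yield no moments of the linearized flow. For data in $\bigcap_{p<\infty}L^p$ there may be no flow to linearize, as uniqueness fails in this class for the unforced equation in the plane [Coi26].

We now describe the model. On $\mathbb T^2=(\mathbb R/2\pi\mathbb Z)^2$ we consider, for vorticities of mean zero,

$$
d\omega+u\cdot\nabla\omega\,dt=L\omega\,dt+\sum_{i=1}^d g_i\,dW^i,\qquad u=u_\omega,\qquad L=\nu\Delta-\lambda. \tag{1}
$$

Here $u_f=\nabla^\perp\Delta^{-1}f$, and $W$ is a standard Brownian motion in $\mathbb R^d$. The viscosity $\nu$ and the drag $\lambda$ lie in $[0,1]$, and both may vanish. Let $\mathcal P$ be the space of real trigonometric polynomials of mean zero, and put $B(f,g)=u_f\cdot\nabla g+u_g\cdot\nabla f$. We impose the following bracket condition throughout.

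**Assumption A.** *The $g_i$ belong to $\mathcal P$, and $\mathcal P$ is the smallest vector space that contains them and is invariant under all the maps $B(g_i,\cdot)$.*

This holds for $\sin x^1,\ \cos x^1,\ \sin(x^1+x^2),\ \cos(x^1+x^2)$. More generally, it holds for the sines and cosines of any finite set of nonzero frequencies that generates $\mathbb Z^2$ and contains two vectors of different lengths; see [MP06, Section 3.1] and [HM06, Section 4].

A *weak solution* is an adapted process, on any filtered probability space for which $W$ is a Brownian motion, whose paths are weakly continuous in $L^4$ and satisfy (1) in distributions. Its velocity is continuous in $(t,x)$. A *tracer* is any adapted solution of $\dot x=u(t,x)$. No uniqueness is assumed for either. For $T>0$ set

$$
M_p=1+\sup_{t\le T}E\|\omega(t)\|_{L^p}^p,\qquad \tau=\min(T,1).
$$

Fix $q,n\ge0$ and orthonormal $e_1,\dots,e_q\in\mathcal P$, and write $\pi f=(\int fe_l)_{l\le q}$. For $x\in(\mathbb T^2)^n$, let $\delta(x)$ be the minimum of $1$ and the distances between the points $x_j$.

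**First main theorem.** *For every $m\in\mathbb N$ there are $p\ge4$ and $C$, depending only on $m,n,\pi$ and the $g_i$, with the following property. Let $\omega$ be a weak solution with $M_p<\infty$, and let $x_1,\dots,x_n$ be tracers. Then the law of*

$$
\big(\pi\omega(T),\ (x_j(T))_{j\le n},\ (u(T,x_j(T)))_{j\le n}\big)
$$

*has a $C^m$ density $\rho(z,x,v)$ on $\{\delta(x)>0\}$, and*

$$
(1+|z|+|v|)^m\,|\partial^\gamma\rho(z,x,v)|\le C\,M_p\,\big(\tau\,\delta(x)\big)^{-p},\qquad |\gamma|\le m. \tag{2}
$$

The next result concerns the velocity at fixed points of space.

**Second main theorem.** *With $m,p,C$ and $\omega$ as above, the random vector $\big(\pi\omega(T),(u(T,x_j))_{j\le n}\big)$ has a density $\rho(\cdot,x,\cdot)$ for every $x$ with $\delta(x)>0$. The function $\rho$ is $C^m$ jointly in $(z,x,v)$ and satisfies (2).*

If the initial vorticity is deterministic and lies in every $L^p$, then each $M_p$ is bounded uniformly in $\nu$ (Lemma 4.1). The densities are then $C^\infty$, and so are all correlation functions away from coinciding points. For instance, the expected vorticity of a randomly forced inviscid vortex patch is smooth at every positive time.

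The proof compares the solution, on a short final time interval, with the solution issuing from a mollification. Short-time comparison as a route to densities is due to Fournier and Printems [FP10] and Debussche and Romito [DR14]; see also [BC17]. To get infinitely many derivatives this way, we need an approximation whose error is an arbitrarily high power of the time step. At the same time, the cost of differentiating it with respect to the noise must not grow with that power.

Lagrangian variables provide such an approximation. Ebin and Marsden [EM70] showed that in these variables the Euler equations lose no derivatives. Holomorphic versions go back to Serfati [Ser95], and the formulation with additive noise is due to Maurelli, Modin and Schmeding [MMS19]. We prove a quantitative version, uniform in $\nu$, in Hölder spaces whose exponent tends to zero with the time step.

Section 1 constructs the Lagrangian solution map. Section 2 shows that its derivative with respect to the noise is nondegenerate. The main theorems are proved in Section 3, and their consequences are discussed in Section 4. Two auxiliary estimates are deferred to the appendices.

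**Notation and conventions.** We write $\nabla^\perp=(-\partial_2,\partial_1)$, let $\Delta^{-1}$ act on the mean-zero part of a function, and sum over repeated indices. The proofs use one large parameter $\Lambda\ge\Lambda_0$, with

$$
\alpha=\Lambda^{-1},\qquad \varepsilon=\Lambda^{-7},\qquad I=[\varepsilon/2,\varepsilon].
$$

The norm $\|\cdot\|_\alpha$ is the supremum norm plus the $\alpha$-Hölder seminorm. The threshold $\Lambda_0$ and the constants $C$ may depend on $n,\pi$ and the $g_i$. They never depend on $\Lambda,\nu,\lambda$ or the solution.

## 1 The Lagrangian equations in Hölder spaces of small exponent

In this section $W$ is a fixed continuous path with $W_0=0$, and time runs over $[0,\sigma]$, where $0<\sigma\le\varepsilon$. We show that the Lagrangian solution is holomorphic in the data and in $W$, with bounds polynomial in $\Lambda$.

**1.1.** For $k\in\{0,1,2\}$ and complex-valued $f$, define

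$$
|f|_{k,t}=\sum_{j\le k}(\nu t)^{j/2}\|\nabla^jf\|_\alpha,\qquad |f|_k=|f|_{k,1}.
$$

If $\nu=0$, only the term $j=0$ is present. Let $\mathcal E_k$ be the Banach space of continuous functions on $(0,\sigma]\times\mathbb T^2$ with finite norm $\|f\|_{\mathcal E_k}=\sup_t|f(t)|_{k,t}$. All these norms are submultiplicative up to an absolute constant. The operator

$$
\mathcal K(f_1,f_2)=\nabla\Delta^{-1}f_1+\nabla^\perp\Delta^{-1}f_2
$$

recovers a vector field of mean zero from its divergence and curl.

**Lemma 1.2.** *We have $|\mathcal Kf|_{k,t}+|D\mathcal Kf|_{k,t}\le C\Lambda|f|_{k,t}$. Moreover, the function*

$$
\Theta(t)=e^{\nu t\Delta}\theta+\int_0^te^{\nu(t-s)\Delta}(\nu\operatorname{div}G+f)(s)\,ds
$$

*satisfies*

$$
\|\Theta\|_{\mathcal E_2}\le C\|\theta\|_\alpha+C\Lambda\sup_s\sqrt{\nu s}\,|G(s)|_{1,s}+C\Lambda\sigma\|f\|_{\mathcal E_0}.
$$

These are Schauder estimates with explicit constants. They are proved in Appendix A.

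**1.3.** Put $\bar\omega=\omega-W^ig_i$. Equation (1) becomes

$$
\mathcal T\bar\omega=W^i(Lg_i-u\cdot\nabla g_i),\qquad \mathcal T=\partial_t+u\cdot\nabla-L. \tag{3}
$$

For smooth initial data, the classical two-dimensional theory gives a unique solution $\bar\omega\in C^1([0,\sigma];C^\infty)$. Its derivatives along smooth families of data and paths solve the linearized equation.

Let $X=\mathrm{id}+\xi$ solve $\dot X=u\circ X$, starting from an area-preserving diffeomorphism $X_0=\mathrm{id}+\xi_0$. Set

$$
\Theta=\bar\omega\circ X,\qquad \Omega=\omega\circ X,\qquad U=u\circ X,\qquad \theta=\Theta(0).
$$

Since $\det DX=1$, the inverse of $DX$ is its adjugate $\mathrm{Id}+\operatorname{adj}D\xi$. Hence

$$
(Du)\circ X=DU+DU\operatorname{adj}D\xi,\qquad (\Delta\bar\omega)\circ X=\Delta\Theta+\operatorname{div}(H\nabla\Theta),
$$

where $H=(\operatorname{adj}DX)(\operatorname{adj}DX)^\top-\mathrm{Id}$. Write $\ell(A)=(A_{11}+A_{22},A_{21}-A_{12})$, so that $\ell(Du)=(0,\omega)$. As $U$ has mean zero, we obtain

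$$
\Omega=\Theta+W^ig_i(X),\qquad U=\mathcal K\big[(0,\Omega)-\ell(DU\operatorname{adj}D\xi)\big], \tag{4}
$$

$$
\begin{aligned}
\xi(t)&=\xi_0+\int_0^tU\,ds,\\
\Theta(t)&=e^{\nu t\Delta}\theta+\int_0^te^{\nu(t-s)\Delta}\Big[\nu\operatorname{div}(H\nabla\Theta)-\lambda\Theta+W^i\big((Lg_i)(X)-U\cdot(\nabla g_i)(X)\big)\Big]ds.
\end{aligned} \tag{5}
$$

These equations make sense for complex data, with no constraint on $\det DX$.

**Proposition 1.4.** *On the set of complex data satisfying*

$$
|\xi_0|_1+|D\xi_0|_1<\Lambda^{-3},\qquad \|\theta\|_\alpha<\Lambda^2,\qquad \|W\|_\infty<5, \tag{6}
$$

*the system (4)–(5) has a solution that is holomorphic in $(\xi_0,\theta,W)$ and satisfies*

$$
\begin{aligned}
\|\xi\|_{\mathcal E_1}+\|D\xi\|_{\mathcal E_1}&\le\Lambda^{-2},\\
\|\Theta\|_{\mathcal E_2}+\|\Omega\|_{\mathcal E_1}&\le C(1+\|\theta\|_\alpha),\\
\|U\|_{\mathcal E_1}+\|DU\|_{\mathcal E_1}&\le C\Lambda^3 .
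\end{aligned}
$$

*For smooth real data as in 1.3, it coincides with the solution described there.*

*Proof.* Give the pairs $(\xi,\Theta)$ the norm

$$
\max\big\{\Lambda^2(\|\xi\|_{\mathcal E_1}+\|D\xi\|_{\mathcal E_1}),\ \Lambda^{-3}\|\Theta\|_{\mathcal E_2}\big\},
$$

and work in the open ball of radius $2$. By the exponential series, the composition of a fixed trigonometric polynomial with $X$ is a bounded holomorphic function of $\xi$ with values in $\mathcal E_1$. Thus $\|\Omega\|_{\mathcal E_1}\le\|\Theta\|_{\mathcal E_2}+C$.

By Lemma 1.2, the operator $U\mapsto\mathcal K\ell(DU\operatorname{adj}D\xi)$ has norm at most $C/\Lambda$ on the space $\{U,DU\in\mathcal E_1\}$. A Neumann series therefore solves (4) uniquely and holomorphically, with

$$
\|U\|_{\mathcal E_1}+\|DU\|_{\mathcal E_1}\le C\Lambda\|\Omega\|_{\mathcal E_1}\le C\Lambda^4.
$$

Let $(\xi',\Theta')$ denote the right-hand side of (5). Time integration has norm at most $2\sigma$ on $\mathcal E_1$, because $\int_0^t\sqrt{t/s}\,ds=2t$. Also $\|H\|_{\mathcal E_1}\le C\Lambda^{-2}$ and $\sqrt{\nu s}\,|H\nabla\Theta|_{1,s}\le C|H|_{1,s}|\Theta|_{2,s}$. Lemma 1.2 and $\sigma\le\Lambda^{-7}$ now give

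$$
\|\xi'\|_{\mathcal E_1}+\|D\xi'\|_{\mathcal E_1}\le C\Lambda^{-3},\qquad
\|\Theta'\|_{\mathcal E_2}\le C\|\theta\|_\alpha+C\Lambda^{-1}\|\Theta\|_{\mathcal E_2}+C\Lambda^{-2}. \tag{7}
$$

So the holomorphic map $(\xi,\Theta)\mapsto(\xi',\Theta')$ sends the ball of radius $2$ into the ball of radius $C/\Lambda$. By Cauchy's estimate it is a contraction of the closed unit ball. Its iterates converge uniformly on the set (6), so the fixed point is holomorphic in the data. The stated bounds follow from (7).

Finally, consider the smooth solution of 1.3. Its norm on $[0,\sigma']$ is continuous in $\sigma'$ and is less than $1$ for small $\sigma'$. Whenever this norm is at most $1$, estimate (7) on $[0,\sigma']$ improves it to $C/\Lambda$. Hence the smooth solution stays in the unit ball, and it is the fixed point. ∎

**1.5.** Given labels $a\in(\mathbb R^2)^n$, define the observable

$$
F=\Big(\Big(\int\Omega\,e_l(X)\Big)_{l},\ (X(a_j))_j,\ (U(a_j))_j\Big)\Big|_{t=\sigma}\in\mathbb C^{q+4n}.
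$$

It is holomorphic on the set (6), where

$$
|F-(0,a,0)|\le C\Lambda^3. \tag{8}
$$

For real solutions, $F$ is the vector in the first main theorem, with positions lifted to $\mathbb R^2$.

Call $\theta$ *admissible* if it is smooth, real and of mean zero, with $\|\theta\|_\alpha\le\Lambda^{3/2}$. Take such a $\theta$, together with $\xi_0=0$, $\sigma=\varepsilon$ and a real path with $\|W\|_\infty\le1$. Then $X(t)$ is $2$-bi-Lipschitz and $|\operatorname{adj}DX|_{1,t}\le C$. By the chain rule, composition with $X(t)^{-1}$ is bounded for $|\cdot|_{2,t}$. Proposition 1.4 therefore gives

$$
\|\omega(t)\|_\alpha\le\tfrac12\Lambda^2,\quad \|Du(t)\|_\infty\le C\Lambda^3\quad(t\le\varepsilon),\qquad |\omega(t)|_2\le C\Lambda^9\quad(t\in I). \tag{9}
$$

## 2 The response to the noise

In this section we fix an admissible $\theta$, labels $a$, and a real path with $\|W\|_\infty\le1$. We take $\xi_0=0$ and $\sigma=\varepsilon$, and write $x_j(t)=X(t,a_j)$. Our aim is a polynomial lower bound for the derivative of $F$ with respect to $W$. The induction over brackets follows [MP06, HM11], with Proposition 1.4 replacing the parabolic estimates used there.

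**2.1.** The linearized equation for the vorticity and the tracers is $\partial_t(\varphi,y)=A_t(\varphi,y)$, where

$$
A_t(\varphi,y)=\Big(L\varphi-B(\omega,\varphi),\ \big(u_\varphi(x_j)+Du(x_j)y_j\big)_j\Big).
$$

Given a smooth $\varphi$ of mean zero and $y\in(\mathbb R^2)^n$, solve this equation from time $t$ to time $\varepsilon$. The resulting variation of $F$ is

$$
P_t(\varphi,y)=\Big(\pi\varphi,\ y,\ \big(u_\varphi(x_j)+Du(x_j)y_j\big)_j\Big)\Big|_{\text{time }\varepsilon}.
$$

For a $C^1$ curve $c_t$ of such pairs, Duhamel's formula gives

$$
\frac{d}{dt}P_t(c_t)=P_t(\dot c_t-A_tc_t). \tag{10}
$$

Put $r_t(g)=P_t(g,0)$. For a piecewise linear path $\phi$ with $\phi_0=0$, it also gives

$$
D_WF[\phi]=\int_0^\varepsilon r_t(g_i)\,\dot\phi^i_t\,dt. \tag{11}
$$

The second estimate in the next lemma is the essential one, since no norm of $\nabla\omega$ appears on its right-hand side.

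**Lemma 2.2.** *For smooth $\varphi$ of mean zero and smooth divergence-free $\zeta$,*

$$
|P_t(\varphi,0)|\le C\Lambda\|\varphi\|_\alpha,\qquad
\big|P_t\big(-\zeta\cdot\nabla\omega(t),(\zeta(x_j(t)))_j\big)\big|\le C\Lambda^6(|\zeta|_1+|D\zeta|_1).
$$

*Proof.* For $t<\varepsilon$, apply Proposition 1.4 on an interval of length $\varepsilon-t$, with labels $x_j(t)$ and path $W_{t+\cdot}-W_t$.

The first quantity is the derivative of $F$ at $s=0$ along the data $(\xi_0,\theta)=(0,\omega(t)+s\varphi)$. The second is its derivative along $(Z_s-\mathrm{id},\omega(t))$, where $Z_s$ is the flow of $\zeta$. Indeed, these data describe the vorticity $\omega(t)\circ Z_s^{-1}$ with tracers at $Z_s(x_j(t))$.

Both bounds are now Cauchy estimates, by (6), (8) and (9). The case $t=\varepsilon$ follows by continuity. ∎

**Lemma 2.3.** *For $g\in\mathcal P$ we have*

$$
\dot r_t(g)=Q_t(g)+W^i_t\,r_t(B(g_i,g)), \tag{12}
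$$

*where $Q(g)$ is $C^1$ in time. On $I$, the quantities $r(g)$, $\dot r(g)$, $Q(g)$ and $\dot Q(g)$ are bounded by $C_g\Lambda^{17}$.*

*Proof.* Write $\zeta=u_g$ and $\bar u=u_{\bar\omega}$. Formula (10) gives (12) with $Q_t(g)=P_t(c_t)$, where

$$
c_t=\big(\varphi,(-\zeta(x_j))_j\big),\qquad \varphi=\zeta\cdot\nabla\bar\omega+\bar u\cdot\nabla g-Lg.
$$

This curve is $C^1$. By (9) and Lemma 1.2, $|u|_2+|Du|_2\le C\Lambda^{10}$ on $I$, and the same holds for $\bar u$. Thus

$$
\psi:=\varphi-\zeta\cdot\nabla\omega=\bar u\cdot\nabla g-Lg-W^i\zeta\cdot\nabla g_i
$$

satisfies $|\psi|_1\le C_g\Lambda^{10}$. Lemma 2.2 now bounds $r$ and $Q$, and hence $\dot r$.

For $\dot Q$, set $[u,\zeta]=u\cdot\nabla\zeta-\zeta\cdot\nabla u$. The two components of $\dot c_t-A_tc_t$ are

$$
\mathcal T\varphi+u_\varphi\cdot\nabla\omega\qquad\text{and}\qquad -\big(([u,\zeta]+u_\varphi)(x_j)\big)_j.
$$

Commuting $\mathcal T$ with $\zeta\cdot\nabla$, we find

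$$
\dot c_t-A_tc_t=(\varphi',0)+\big(-\zeta'\cdot\nabla\omega,(\zeta'(x_j))_j\big),
$$

where $\zeta'=-[u,\zeta]-u_\varphi$ is divergence-free and

$$
\varphi'=\zeta\cdot\nabla(\mathcal T\bar\omega)-W^i[u,\zeta]\cdot\nabla g_i-\nu\big(\Delta\zeta\cdot\nabla\bar\omega+2\partial_k\zeta\cdot\nabla\partial_k\bar\omega\big)+\mathcal T(\bar u\cdot\nabla g-Lg).
$$

We first bound $\varphi'$. By (3), its first two terms involve only $u$ and $Du$. The third is controlled by $|\bar\omega|_2$. In the fourth we use $\Delta\bar u=\nabla^\perp\bar\omega$ and

$$
\partial_t\bar u=-\nabla^\perp\Delta^{-1}\operatorname{div}(u\omega)+\nu\nabla^\perp\omega-\lambda u,\qquad \|u\omega\|_\alpha\le C\Lambda^5.
$$

Altogether $\|\varphi'\|_\alpha\le C_g\Lambda^{10}$.

Next, $\zeta'=-u\cdot\nabla\zeta-u_\psi+\zeta^\sharp$, where $\zeta^\sharp=\zeta\cdot\nabla u-u_{\zeta\cdot\nabla\omega}$. This last field has mean zero, and the second derivatives of $u$ cancel in its divergence and curl:

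$$
\operatorname{div}\zeta^\sharp=\partial_k\zeta_l\,\partial_lu_k,\qquad
\operatorname{curl}\zeta^\sharp=\partial_1\zeta\cdot\nabla u_2-\partial_2\zeta\cdot\nabla u_1.
$$

Lemma 1.2 therefore gives $|\zeta'|_1+|D\zeta'|_1\le C_g\Lambda^{11}$. We conclude by (10) and Lemma 2.2. ∎

**Lemma 2.4.** *There is a finite set $\mathcal P_0\subset\mathcal P$, depending only on $n$ and $\pi$, such that if $\delta(x(\varepsilon))\ge1/\Lambda$, then for every unit vector $\eta\in\mathbb R^{q+4n}$,*

$$
\max_{g\in\mathcal P_0}\big(|\eta\cdot r_\varepsilon(g)|+|\eta\cdot\dot r_\varepsilon(g)|\big)\ge C^{-1}\Lambda^{-4n-17}.
$$

*Proof.* Write $x_j=x_j(\varepsilon)$ and $S(x)=2-\cos x^1-\cos x^2$. For $k=(K,0)$ or $k=(0,K)$, put

$$
\psi_{j,k}(x)=\sin(k\cdot(x-x_j))\prod_{l\ne j}\frac{S(x-x_l)}{S(x_j-x_l)}.
$$

Fix the integer $K$, in terms of $n$ and $\pi$, so large that the frequencies of $\psi_{j,k}$ avoid zero and those of the $e_l$. The gradient of $\psi_{j,k}$ equals $k$ at $x_j$ and vanishes at the other points $x_l$. Its coefficients are $O(\Lambda^{2n})$.

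Using the functions $\Delta\psi_{j,k}$ and $e_l$, we see that $g\mapsto(\pi g,(u_g(x_j))_j)$ has a right inverse of norm at most $C\Lambda^{2n}$, with values in a fixed finite-dimensional subspace of $\mathcal P$. Let $\mathcal P_0$ be a basis of this subspace.

Now $r_\varepsilon(g)=(\pi g,0,(u_g(x_j))_j)$, while the middle component of $\dot r_\varepsilon(g)$ is $(-u_g(x_j))_j$. We match first the middle component of $\eta$ and then the other two. By Lemma 2.3, this gives

$$
\eta=\dot r_\varepsilon(g')+r_\varepsilon(g''),\qquad \|g'\|+\|g''\|\le C\Lambda^{4n+17}.
$$

Take the scalar product with $\eta$. ∎

To pass from $\mathcal P_0$ to the forced directions we use the roughness of Brownian paths, in the sense of Hairer and Pillai [HP13].

**2.5.** Let $\mathcal G$ be the set of paths on $[0,\varepsilon]$, starting from zero, such that

$$
|W_t-W_s|\le|t-s|^{1/3},\qquad \operatorname{osc}_{J}(e\cdot W)\ge|J|^{2/3}
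$$

for all $s,t$, all intervals $J\subset[0,\varepsilon]$ and all unit vectors $e\in\mathbb R^d$. In Appendix B we check that, for Brownian motion,

$$
\mathbb P(W\notin\mathcal G)\le C_k\Lambda^{-k}\quad\text{for every }k. \tag{13}
$$

**Proposition 2.6.** *There is $b\ge1$, depending only on $n,\pi$ and the $g_i$, such that if $W\in\mathcal G$ and $\delta(x(\varepsilon))\ge1/\Lambda$, then*

$$
\max_i\sup_{t\in I}|\eta\cdot r_t(g_i)|\ge\Lambda^{-b}\qquad\text{for every unit vector }\eta.
$$

*Proof.* Put $N(g)=\sup_I|\eta\cdot r(g)|$ and $N'(g)=\sup_I|\eta\cdot\dot r(g)|$, and let $0<h\le\varepsilon/4$. By Lemma 2.3, $\dot r(g)$ is $1/3$-Hölder on $I$ with constant $C_g\Lambda^{17}$. Averaging it over an interval of length $h$ gives

$$
N'(g)\le2h^{-1}N(g)+C_g\Lambda^{17}h^{1/3}. \tag{14}
$$

If $s,t,t'$ lie in an interval $J\subset I$ of length $h$, the same lemma gives

$$
\eta\cdot\big(\dot r_t(g)-\dot r_{t'}(g)\big)=\eta\cdot r_s(B(g_i,g))\,(W^i_t-W^i_{t'})+O_g(\Lambda^{17}h).
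$$

Take the supremum over $t,t'\in J$ and use the lower bound on oscillations. We obtain, for each $i$,

$$
N(B(g_i,g))\le2h^{-2/3}N'(g)+C_g\Lambda^{17}h^{1/3}. \tag{15}
$$

Call $g$ *controlled* if for every $k\ge1$ there are $k'$ and $C$, independent of $\Lambda$ and of all data, such that $\max_iN(g_i)\le\Lambda^{-k'}$ implies $N(g)\le C\Lambda^{-k}$. The controlled polynomials form a vector space containing the $g_i$.

Suppose that $g$ is controlled. Taking $h=\Lambda^{-3(k+17)}$ in (14) gives the same property for $N'(g)$. Then (15) shows that each $B(g_i,g)$ is controlled. By Assumption A, all of $\mathcal P$ is controlled.

Since $\mathcal P_0$ is finite, there is thus a $b$ such that $\max_iN(g_i)\le\Lambda^{-b}$ implies $N(g)+N'(g)\le C\Lambda^{-4n-18}$ for all $g\in\mathcal P_0$. For large $\Lambda_0$ this contradicts Lemma 2.4. ∎

## 3 Smoothness of the densities

We now combine the two previous sections to estimate Fourier transforms.

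**3.1.** Fix $m$ and $\delta\in(0,1]$. Choose a smooth function $\chi_\delta$ on $(\mathbb T^2)^n$ that equals $1$ where $\delta(x)\ge\delta$, vanishes where $\delta(x)\le\delta/2$, and satisfies $|\partial^\gamma\chi_\delta|\le C_\gamma\delta^{-|\gamma|}$. For a monomial $\mu(z,v)$ of degree at most $m$ and a frequency $\kappa\in\mathbb R^q\times\mathbb Z^{2n}\times\mathbb R^{2n}$, set

$$
\Psi(z,x,v)=\chi_\delta(x)\,\mu(z,v)\,e^{\mathrm i\kappa\cdot(z,x,v)}.
$$

### Smooth solutions on a short time interval

**Proposition 3.2.** *There is $b_1\ge1$, depending only on $n,\pi$ and the $g_i$, with the following property. Let $\Lambda\ge\max(\Lambda_0,2/\delta)$ and $\kappa\ne0$. For all admissible $\theta$, all labels $a$ and all $k\in\mathbb N$,*

$$
\big|E\big[\mathbf 1_{\mathcal G}(W)\,\Psi(F)\big]\big|\le C_{k,m}\,\Lambda^{3m}\Big(\big(\Lambda^{b_1}/|\kappa|\big)^k+\Lambda^{-k}\Big).
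$$

*Proof.* Put $\Phi=\kappa\cdot F/|\kappa|$. Divide $[0,\varepsilon]$ into $R$ intervals of equal length $h$, where $R$ is even and $\Lambda^{b+18}\le R\le2\Lambda^{b+18}$. Let $Y\in\mathbb R^{dR}$ be the vector of increments of $W$, and let $W^\circ$ be $W$ minus its piecewise linear interpolation. Then $Y$ and $W^\circ$ are independent. All derivatives below are taken in $Y$, with $W^\circ$ fixed.

By (11), the partial derivatives of $\Phi$ are the averages of $\kappa\cdot r_t(g_i)/|\kappa|$ over the grid intervals. Proposition 2.6 and the bound on $\dot r$ show that

$$
|\nabla\Phi|\ge\tfrac12\Lambda^{-b}\qquad\text{if }W\in\mathcal G\text{ and }\chi_\delta(x(\varepsilon))\ne0.
$$

Take a smooth $\chi:\mathbb R\to[0,1]$ equal to $1$ on $[0,1]$ and to $0$ on $[4,\infty)$, and define

$$
\mathfrak a=\mathbf 1_{\{\|W^\circ\|_\infty\le2\}}\ \prod_{l=1}^R\chi(|W_{lh}|^2)\ \big(1-\chi(16\Lambda^{2b}|\nabla\Phi|^2)\big)\ (\chi_\delta\mu)(F).
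$$

The first two factors force $\|W\|_\infty\le4$. Hence $\mathfrak a$, extended by zero, is smooth and compactly supported in $Y$, and $|\mathfrak a|\le C_m\Lambda^{3m}$. On $\mathcal G$ we have $\mathfrak a\,e^{\mathrm i|\kappa|\Phi}=\Psi(F)$. By (13), it suffices to estimate $E[\mathfrak a\,e^{\mathrm i|\kappa|\Phi}]$.

Let $\mathfrak g$ be the Gaussian density of $Y$, and put $V=\nabla\Phi/|\nabla\Phi|^2$. Integrating by parts $k$ times gives

$$
\Big|\int\mathfrak a\,\mathfrak g\,e^{\mathrm i|\kappa|\Phi}\,dY\Big|\le|\kappa|^{-k}\int\big|\mathcal V^k(\mathfrak a\mathfrak g)\big|\,dY,\qquad \mathcal Vf=\operatorname{div}(Vf).
$$

On the support of $\mathfrak a$ we have $|\nabla\Phi|\ge\Lambda^{-b}/4$. There, Cauchy's estimates and (8) also give $|\partial^\gamma F|\le C_{|\gamma|}\Lambda^3$ for $|\gamma|\ge1$. The quantities $R$, $1/h$ and $1/\delta$ are bounded by fixed powers of $\Lambda$. By the product and chain rules, there is thus an exponent $b'$, independent of $\gamma$ and $m$, such that

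$$
|\partial^\gamma V|\le C\Lambda^{b'(1+|\gamma|)}\ \text{ on }\operatorname{supp}\mathfrak a,\qquad
|\partial^\gamma\mathfrak a|\le C\Lambda^{3m+b'|\gamma|},\qquad
\|\partial^\gamma\mathfrak g\|_{L^1}\le C\Lambda^{b'|\gamma|}.
$$

Here $C$ may depend on $|\gamma|$ and $m$, but not on $R$.

The expression $\mathcal V^k(\mathfrak a\mathfrak g)$ has at most $C_k(dR)^k$ terms. Each contains $k$ factors coming from $V$, and $k$ derivatives in total. Its $L^1$ norm is therefore at most $C_{k,m}\Lambda^{3m+b_1k}$, with $b_1=2b'+b+18$. Integrating over $W^\circ$ finishes the proof. ∎

### From smooth solutions to weak solutions

*Proof of the first main theorem.* Let $N=q+4n$ and choose

$$
p=12\big(3m+2b_1+2+2b_1(m+N+1)\big). \tag{16}
$$

Constants may now depend on $m$. Let $F^*$ be the random vector in the theorem. Given $\kappa$, set $\Lambda=|\kappa|^{1/(2b_1)}$. Assume for now that $\Lambda\ge\Lambda_1/(\tau\delta)$, where $\Lambda_1\ge\Lambda_0$ is a large constant. In particular, $t_0=T-\varepsilon$ is nonnegative.

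*Step 1: the approximation.* Let $\theta$ be a standard mollification of $\omega(t_0)$ at the length scale $\Lambda^{-p/4}$. On the event $E_0=\{\|\omega(t_0)\|_{L^p}\le\Lambda^{1/2}\}$ we have $\|\theta\|_\infty\le C\Lambda$ and $\|\nabla\theta\|_\infty\le C\Lambda^{1+p/4}$. By interpolation,

$$
\|\theta\|_\alpha\le C\Lambda^{1+p/(4\Lambda)}\le\Lambda^{3/2}.
$$

So $\theta$ is admissible. This is the reason for the choice $\alpha=1/\Lambda$.

Let $\tilde\omega$ be the smooth solution starting from $\theta$ at time $t_0$ and driven by $\tilde W=W_{t_0+\cdot}-W_{t_0}$. Let $F$ be its observable, with labels $a_j\in[0,2\pi)^2$ representing $x_j(t_0)$. The path $\tilde W$ is independent of the past at time $t_0$. Conditioning on that past, Proposition 3.2 gives, for $E_1=E_0\cap\{\tilde W\in\mathcal G\}$,

$$
\big|E[\mathbf 1_{E_1}\Psi(F)]\big|\le C\Lambda^{3m-p}. \tag{17}
$$

*Step 2: the error.* The noise cancels in the equation for $\hat u=u-\tilde u$, which reads

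$$
\partial_t\hat u+u\cdot\nabla\hat u+\hat u\cdot\nabla\tilde u+\nabla\hat p=L\hat u.
$$

Pathwise, $\hat u\in L^\infty_tW^{1,4}$ and $\partial_t\hat u\in L^\infty_tH^{-1}$, so we may test the equation with $\hat u$. On $E_1$, (9) gives $\int_{t_0}^T\|D\tilde u\|_\infty\,dt\le1$. Hence

$$
\|\hat u(t)\|_{L^2}\le C\|\hat u(t_0)\|_{L^2}\le C\Lambda^{1/2-p/4}.
$$

The Gagliardo–Nirenberg inequality $\|\hat u\|_\infty\le C\|\hat u\|_{L^2}^{1/3}\|\operatorname{curl}\hat u\|_{L^4}^{2/3}$ and (9) then yield

$$
\|\hat u(t)\|_\infty\le C\Lambda^{2-p/12}\big(1+\|\omega(t)\|_{L^p}\big). \tag{18}
$$

Lift the tracers to $\mathbb R^2$, starting from $a_j$. By Gronwall's inequality, the position components of $F^*$ and $F$ differ by at most $C\int_{t_0}^T\|\hat u\|_\infty\,dt$. Consequently,

$$
|F^*-F|\le C\|\hat u(T)\|_\infty+C\Lambda^3\int_{t_0}^T\|\hat u\|_\infty\,dt\quad\text{on }E_1,
$$

and so $E[\mathbf 1_{E_1}|F^*-F|]\le CM_p\Lambda^{2-p/12}$.

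Let $E_2=E_1\cap\{\|\omega(T)\|_{L^p}\le\Lambda\}$. On $E_2$, the $(z,v)$ components of both $F^*$ and $F$ are $O(\Lambda^3)$, so

$$
|\Psi(F^*)-\Psi(F)|\le C\Lambda^{3m+2b_1}|F^*-F|.
$$

By Chebyshev's inequality and (13), $\mathbb P(E_2^c)\le CM_p\Lambda^{-p/2}$. We always have $|\Psi(F^*)|\le C(1+\|\omega(T)\|_{L^p})^m$, and on $E_1$ we have $|\Psi(F)|\le C\Lambda^{3m}$. Therefore

$$
E\big[\mathbf 1_{E_2^c}|\Psi(F^*)|\big]+E\big[\mathbf 1_{E_1\setminus E_2}|\Psi(F)|\big]\le CM_p\Lambda^{3m-p/2}.
$$

Combining these bounds with (17) and (16), we arrive at

$$
|E\Psi(F^*)|\le CM_p\Lambda^{3m+2b_1+2-p/12}=CM_p|\kappa|^{-m-N-1}. \tag{19}
$$

*Step 3: Fourier inversion.* Estimate (19) holds for $|\kappa|\ge(\Lambda_1/(\tau\delta))^{2b_1}$. For smaller $\kappa$ we use $|E\Psi(F^*)|\le CM_p$. Summing and integrating over the frequencies,

$$
\int(1+|\kappa|)^m\,|E\Psi(F^*)|\,d\kappa\le CM_p(\tau\delta)^{-2b_1(m+N)}\le CM_p(\tau\delta)^{-p}.
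$$

Thus $\chi_\delta\mu$ times the law of $F^*$ has a density whose $C^m$ norm obeys this bound. Taking $\mu=1$ and all $\delta$ defines $\rho$. Near a given point take $\delta=\delta(x)/2$. Letting $\mu$ range over all monomials of degree at most $m$, Leibniz's rule gives (2). ∎

*Proof of the second main theorem.* We apply the same argument to the finite measure $\Pi$ defined by

$$
\int f\,d\Pi=E\int_{(\mathbb T^2)^n}f\big(\pi\omega(T),x,(u(T,x_j))_j\big)\,dx.
$$

The flow of $\tilde u$ preserves area, so

$$
\int\Psi\big(\pi\tilde\omega(T),x,(\tilde u(T,x_j))_j\big)\,dx=\int_{[0,2\pi)^{2n}}\Psi(F)\,da.
$$

Since Proposition 3.2 is uniform in $a$, estimate (17) holds for this integral. In Step 2 the two vectors are now evaluated at the same $x$, and they differ by at most $C\|\hat u(T)\|_\infty$, which is bounded by (18). Hence (19) holds for $\int\Psi\,d\Pi$. By Step 3, $\Pi$ has a density $\rho$ satisfying (2) on $\{\delta(x)>0\}$.

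For continuous compactly supported $f$, the two functions

$$
x\mapsto Ef\big(\pi\omega(T),(u(T,x_j))_j\big),\qquad x\mapsto\int f(z,v)\,\rho(z,x,v)\,dz\,dv
$$

are continuous on $\{\delta(x)>0\}$ and agree almost everywhere. They therefore agree at every such $x$. ∎

## 4 Consequences and scope of the results

It remains to verify the moment hypothesis in the cases of interest.

### Moments of the vorticity

**Lemma 4.1.** *Let $p\ge4$. Every weak solution satisfies*

$$
M_p\le C_p\big(1+E\|\omega(0)\|_{L^p}^p+\min(T,1/\lambda)^{p/2}\big).
$$

*Every stationary weak solution satisfies $M_p\le C_p\lambda^{-p/2}$ if $\lambda>0$, and $M_p\le C_p\nu^{-p/2}$ if $\lambda=0<\nu$.*

*Proof.* Define $\beta$ by $\beta(0)=\beta'(0)=0$ and $\beta''(s)=p(p-1)\min(|s|,K)^{p-2}$. Then $s\beta'\ge\beta$ and $\beta''\le C_p\beta^{1-2/p}$, and $\beta(s)$ increases to $|s|^p$ as $K\to\infty$.

Mollify (1) in space and apply Itô's formula to $e^{\lambda t}\int\beta$. The viscous term is nonpositive. The transport commutator tends to zero in $L^1_tL^2$ by the commutator lemma of [DL89], since $u\in L^\infty_tW^{1,4}$ and $\omega\in L^\infty_tL^4$.

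Let $A=\{\|\omega(0)\|_{L^4}\le R\}$ and $y(t)=E[\mathbf 1_A\int\beta(\omega(t))]$. Localizing the martingale and using the inequalities of Fatou and Jensen, we obtain

$$
y(t)\le e^{-\lambda t}y(0)+C_p\int_0^te^{-\lambda(t-s)}\min\big(y(s)^{1-2/p},K^{p-2}\big)\,ds.
$$

Thus $\sup_{t\le T}y(t)$ is finite, and then at most $2y(0)+C_p\min(T,1/\lambda)^{p/2}$. Letting $R,K\to\infty$ proves the first claim.

If $\lambda>0$, the same inequality gives $\limsup_{t\to\infty}y(t)\le C_p\lambda^{-p/2}$. For a stationary solution,

$$
E\min\Big(R',\int\beta(\omega(0))\Big)\le y(t)+R'\,\mathbb P(A^c).
$$

Let $t,R,R',K$ tend to infinity, in this order.

If $\lambda=0<\nu$, all Sobolev norms have finite stationary moments [KS12, Chapter 2]. Itô's formula gives

$$
\nu E\int|\omega|^{p-2}|\nabla\omega|^2\le C_pE\|\omega\|_{L^p}^{p-2}.
$$

For $\omega$ of mean zero one has $\int|\omega|^p\le C_p\int|\omega|^{p-2}|\nabla\omega|^2$, by the usual compactness proof of Poincaré's inequality applied to $|\omega|^{p/2-1}\omega$. Hölder's inequality concludes. ∎

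### Correlation functions and the inviscid limit

**Corollary 4.2.** *Fix $T>0$, and consider either all weak solutions with a given initial vorticity in $\bigcap_{p<\infty}L^p$, or all stationary weak solutions with a given drag $\lambda>0$. The following statements hold, with bounds uniform in $\nu\in[0,1]$.*

1. *The density of $\pi\omega(T)$ is a Schwartz function.*
2. *For every polynomial $f$, the correlation function $Ef(u(T,x_1),\dots,u(T,x_n))$ is $C^\infty$ on $\{\delta(x)>0\}$. Each of its derivatives is bounded by a constant times a power of $1/\delta(x)$.*
3. *Suppose that along a sequence of such solutions, for instance with $\nu\to0$, the laws of $u(T)$ converge weakly on $C(\mathbb T^2;\mathbb R^2)$. Then the densities of the second main theorem converge in $C^\infty_{\mathrm{loc}}(\{\delta(x)>0\})$. For each such $x$, the corresponding laws converge in total variation.*

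*For stationary solutions with $\lambda=0<\nu$, the bounds in 1 and 2 grow at most polynomially in $1/\nu$.*

*Proof.* By Lemma 4.1, the second main theorem applies for every $m$. Statement 1 is the case $n=0$. Statement 2 follows by taking $q=0$ and integrating (2) against $f(v)$. In statement 3, the densities are precompact by (2) and the Arzelà–Ascoli theorem, and weak convergence identifies the limit. The uniform decay in $(z,v)$ gives convergence in $L^1$. The final assertion follows from the last bound of Lemma 4.1. ∎

### What is not covered

The restriction to distinct points in the second main theorem is necessary, since for $x_1=x_2$ the law is carried by $\{v_1=v_2\}$. We have not optimized the exponent $p$, which by (16) is linear in $m$.

At fixed $\nu>0$, [MP06] also proves strict positivity of the densities and allows arbitrary test functions in $L^2$. We do not address these two points. Our constants depend on the $g_i$, so the theorems give no uniform information when the noise is scaled by $\sqrt\nu$, as in the Eulerian limit of [KS12].

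## Appendix A. Linear estimates

*Proof of Lemma 1.2.* Let $\Delta_j$, $j\ge-1$, be the periodic Littlewood–Paley blocks. For $0<\alpha\le1/2$, summing geometric series gives

$$
C^{-1}\sup_j2^{j\alpha}\|\Delta_jf\|_\infty\le\|f\|_\alpha\le C\alpha^{-1}\sup_j2^{j\alpha}\|\Delta_jf\|_\infty, \tag{20}
$$

with an absolute constant $C$. The operators $\mathcal K$ and $D\mathcal K$ are uniformly bounded on the blocks and commute with derivatives. This proves the first claim.

The second claim is immediate for $\nu=0$, so let $\nu>0$. The heat kernel gives

$$
\|\nabla^ke^{\nu t\Delta}f\|_\alpha\le C_k(\nu t)^{-k/2}\|f\|_\alpha. \tag{21}
$$

For $f$ of mean zero we also have $\|\Delta_je^{\nu t\Delta}f\|_\infty\le Ce^{-c\nu t4^j}\|\Delta_jf\|_\infty$; see [BCD11, Chapter 2]. Integrating in time and using (20),

$$
\nu\Big\|\nabla^2\int_{t'}^te^{\nu(t-s)\Delta}f(s)\,ds\Big\|_\alpha\le C\Lambda\sup_{t'<s\le t}\|f(s)\|_\alpha.
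$$

Together with (21) for $k=0,1$, this yields

$$
\Big|\int_{t'}^te^{\nu(t-s)\Delta}f(s)\,ds\Big|_{2,t}\le C\Lambda t\sup_{t'<s\le t}\|f(s)\|_\alpha. \tag{22}
$$

Estimates (21) and (22) handle the terms with $\theta$ and $f$.

For the remaining term put $\Gamma=\sup_s\sqrt{\nu s}\,|G(s)|_{1,s}$. On $[t/2,t]$ we have $\nu\|\operatorname{div}G\|_\alpha\le C\Gamma/t$, so (22) bounds this part of the integral by $C\Lambda\Gamma$. By (21), the part over $[0,t/2]$ is at most

$$
C\nu(\nu t)^{-1/2}\int_0^{t/2}\Gamma(\nu s)^{-1/2}\,ds\le C\Gamma.\qquad∎
$$

## Appendix B. Roughness of Brownian paths

*Proof of (13).* By scaling, the $1/3$-Hölder seminorm of $W$ on $[0,\varepsilon]$ has the law of $\varepsilon^{1/6}$ times a fixed random variable with all moments. This handles the first condition in 2.5.

Assume that this condition holds. Every interval $J\subset[0,\varepsilon]$ contains a dyadic subinterval of $[0,\varepsilon]$ of length $h\ge|J|/4$, and $|J|^{2/3}\le3h^{2/3}$. The second condition therefore holds if $e\cdot W$ oscillates by at least $4h^{2/3}$ on every dyadic interval of length $h$, for every $e$ in an $h$-net of the unit sphere.

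Such an interval contains $\lfloor h^{-1/3}\rfloor$ independent increments of standard deviation $h^{2/3}$. So for one interval and one $e$, the probability of failure is at most $Ce^{-ch^{-1/3}}$. There are at most $Ch^{-1-d}$ such pairs. Summing over $h=2^{-j}\varepsilon$, $j\ge0$, gives (13). ∎
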